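\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Low discrepancy in several real bases]{Simultaneous low discrepancy of real geometric progressions modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\beta_1,\beta_2,\dots$ be real numbers greater than one. Levin proved in 1979 that there is an $\alpha$ for which every sequence $(\alpha\beta_j^n)_{n\ge1}$ has discrepancy at most $N^{-1/2+o(1)}$ modulo one. We replace the exponent $1/2$ by the optimal exponent $1$. For finitely many bases the discrepancy is within a power of $\log N$ of $1/N$. No arithmetic condition is imposed on the bases, and the admissible $\alpha$ form a set of full Hausdorff dimension.
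\end{abstract}

\maketitle

\section{Introduction}

The \emph{discrepancy} of a real sequence $(x_n)_{n=1}^\infty$ is
\[
D_N(x_n):=\sup_{I\subseteq[0,1)}\Bigl|\frac1N\#\{1\le n\le N:\ \{x_n\}\in I\}-|I|\Bigr|,
\]
where $I$ runs over intervals. It tends to zero exactly when the sequence is uniformly distributed modulo one. By a theorem of Schmidt \cite{Sch}, every sequence satisfies $D_N\gg(\log N)/N$ for infinitely many $N$.

Typical geometric progressions are far from this bound. For any real $\beta>1$ and almost all $\alpha$, the discrepancy of $(\alpha\beta^n)$ obeys a law of the iterated logarithm, and is infinitely often of order $\sqrt{(\log\log N)/N}$; see Philipp \cite{Ph} and Fukuyama \cite{Fu}. Korobov \cite{Ko} asked how small it can be for a well-chosen $\alpha$. For a single \emph{integer} base, Levin \cite{Le2} attained $O((\log N)^2/N)$ by a combinatorial construction of the digits of $\alpha$.

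Such constructions do not apply when the base is an arbitrary real number, or when one $\alpha$ has to serve several unrelated bases. In this generality the best result known to us is also due to Levin \cite{Le1} (see \cite{AB} for a modern account). Given countably many real bases $\beta_j>1$ and a function $\omega(N)\to\infty$, he found an $\alpha$ such that
\[
D_N(\alpha\beta_j^n)\ll_j\frac{(\log N)^2\,\omega(N)}{\sqrt N}\qquad\text{for all }j.
\]
For the set of all integer bases, Aistleitner, Becher, Scheerer and Slaman \cite{ABSS} improved this to $O_j(N^{-1/2})$. We determine the correct power of $N$ in Levin's setting.

\begin{thm}\label{thm:finite}
Let $\beta_1,\dots,\beta_k>1$ and $\lambda_1,\dots,\lambda_k>0$ be real numbers. The set of $\alpha$ for which
\[
D_N(\alpha\lambda_j\beta_j^n)\ll\frac{(\log N)^{20k+31}}{N}\qquad(1\le j\le k)
\]
as $N\to\infty$ has Hausdorff dimension one in every non-empty open interval.
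\end{thm}

\begin{thm}\label{thm:countable}
Let $\beta_j>1$ and $\lambda_j>0$ be real numbers, $j=1,2,\dots$, and let $\omega(N)\to\infty$ arbitrarily slowly. The set of $\alpha$ for which
\[
D_N(\alpha\lambda_j\beta_j^n)\ll_j\frac{(\log N)^{\omega(N)}}{N}\qquad\text{for all }j
\]
as $N\to\infty$ has Hausdorff dimension one in every non-empty open interval.
\end{thm}

For example, one $\alpha$ gives discrepancy $N^{-1+o(1)}$ in all real algebraic bases $\beta>1$, together with $e$, $\pi$ and any countable set of Liouville numbers greater than one. We have not optimized the power of the logarithm, and we do not know whether $\omega(N)$ can be replaced by a constant.

\subsection{Outline of the proof}
We choose the binary digits of $\alpha$ at random, block by block, with a slight bias that pushes the Weyl sums accumulated so far towards zero. A restoring force which is linear in the current error is the idea behind the self-balancing walk of Alweiss, Liu and Sawhney \cite{ALS}. Biasing random points in order to lower their discrepancy appears in \cite{DFGR}, and treating blocks of a lacunary sum as martingale differences is classical \cite{PS}.

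The obstacle is that two frequencies $h\lambda_j\beta_j^n$ and $h'\lambda_{j'}\beta_{j'}^{n'}$ may be extremely close. The quotient of the corresponding exponentials is then fixed by digits chosen long before, so the two cannot be steered separately. In Section \ref{sec:counting} we count these near-relations. As in \cite{RZ} and its real-valued version \cite{CY}, the first step is that lacunarity confines related terms to a logarithmic range of indices. We show that, once redundant Weyl sums are discarded, almost all the differences of nearly equal frequencies fall into a few lacunary runs. In Section \ref{sec:proof} we deduce that the linear map from the bias to its effect is close to the identity. Inverting this map produces the restoring force, and a martingale inequality finishes the proof.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, and $\av_J$ for the Lebesgue average over an interval $J$. We fix a dyadic interval $J_0$, in which $\alpha$ will lie. Implied constants may depend on $J_0$ and on the $k$ progressions under consideration. The parameter $T$ is a large power of two and $L:=\log T$. A quantity is \emph{negligible} if it is $O(T^{O(1)}e^{-L^2})$.

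\section{Counting near-relations}\label{sec:counting}

A \emph{point} is a number $a=\lambda_j\beta_j^\nu$, and its \emph{scale} is $\log a$. Points with different labels $(j,\nu)$ are regarded as different. We say that a point lies in an interval of scales if its scale does. In this section we study the points in $[T,2T)$.

Put $W:=L^4$. Dirichlet's theorem on simultaneous approximation, applied to the numbers $L^2/\log\beta_j$, gives a multiple $R$ of $L^2$ and positive integers $p_1,\dots,p_k$ such that
\begin{equation}\label{eq:dirichlet}
|p_j\log\beta_j-R|\le\frac1W\quad(1\le j\le k),\qquad L^2\le R\ll L^{4k+2}.
\end{equation}
Set $B:=RW$. We split the progressions into $O(R)$ \emph{strands} $i=(j,r)$, $0\le r<p_j$, with points
\[
a_{i,n}:=\lambda_j\beta_j^{\,r+p_jn}.
\]
By \eqref{eq:dirichlet}, all strands have nearly the same ratio $e^R$. A \emph{stream} is a pair $\sigma=(i,h)$ consisting of a strand and a positive integer $h=h_\sigma$. Its points are those of the strand.

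A \emph{window} is an interval of scales $[x,x')$ with $B\le x'-x<2B$. It contains $O(B)$ points. The points in its middle third are its \emph{control points}, and each strand has $\asymp W$ of them.

The purpose of this section is the following statement.

\begin{prop}\label{prop:main}
There are $O(RL^2)$ disjoint intervals $[u,u+H)\subseteq[T+B,2T-B]$, called \emph{ranges}, which have lengths $H\ge B$ and cover $[T,2T)$ up to a set of measure $O(RLB)$. For each range there is a set $\cS$ of streams with $h_\sigma\le H$ having the following properties.

\smallskip
\noindent{\rm(a)} For $u\le y\le u+H$, let $S_\sigma(y,\alpha)$ be the sum of $e(h_\sigma a\alpha)$ over the points $a$ of $\sigma$ in $[u,y)$. Given numbers $|c_\sigma|\le1/h_\sigma$, there are numbers $c'_\sigma\ll1/h_\sigma$ such that, for all such $y$ and all $\alpha\in J_0$,
\[
\sum_{\sigma:\,h_\sigma\le H}c_\sigma S_\sigma(y,\alpha)=\sum_{\sigma\in\cS}c'_\sigma S_\sigma(y,\alpha)+O(RL).
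\]

\noindent{\rm(b)} Fix a window $[x,x')$ in the range and a stream $\sigma'\in\cS$. Consider the triples $(\sigma,a,a')$ in which $\sigma\in\cS$, $a$ is a point of $\sigma$ in the window, $a'$ is a control point of $\sigma'$, $(\sigma,a)\ne(\sigma',a')$, and
\begin{equation}\label{eq:near}
|h_\sigma a-h_{\sigma'}a'|\le e^x.
\end{equation}
Apart from $O(L^2)$ exceptions, these triples can be divided into $O(\log H)$ \emph{runs}. Within a run $\sigma$ is constant, and the differences $h_\sigma a-h_{\sigma'}a'$ can be listed as $m_1,\dots,m_w$ with
\begin{equation}\label{eq:run}
w\ll W,\qquad |m_1|\ge e^H,\qquad |m_{l+1}|\ge T|m_l|.
\end{equation}
\end{prop}

For two streams $(i,h)$, $(i',h')$ and a shift $s\in\mathbb Z$ we write
\begin{equation}\label{eq:delta}
\Delta_n:=ha_{i,n+s}-h'a_{i',n},\qquad
\varepsilon_n:=\log\frac{ha_{i,n+s}}{h'a_{i',n}}.
\end{equation}
If $|\varepsilon_n|\le1$, then $|\Delta_n|\asymp h'a_{i',n}|\varepsilon_n|$. The function $n\mapsto\varepsilon_n$ is affine, say with slope $\eta$. Thus $|\varepsilon_n|\ge|\eta|/2$ for all integers $n$ but at most one. For every $n$ other than this exception,
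\begin{equation}\label{eq:affine}
|\varepsilon_{n'}|\le(1+2|n'-n|)\,|\varepsilon_n|\qquad(n'\in\mathbb Z).
\end{equation}

We first choose the ranges so that a persistent relation is either essentially exact or far from exact.

\begin{lem}\label{lem:ranges}
There are ranges as in the first sentence of Proposition \ref{prop:main} with the following property. Let $h,h'\le H$, and let $n$ run over the integers for which $a_{i',n}$ lies in the range $[u,u+H)$. If $|\Delta_n|\le e^H$ for two values of $n$, then $|\Delta_n|\le e^{-H}$ for all of them.
\end{lem}

\begin{proof}
Call a function $\varepsilon$ as in \eqref{eq:delta}, with $h,h'\le T$, \emph{deep} if $|\varepsilon_n|\le e^{-T/2}$ for two values of $n$ with $a_{i',n}$ in $[T,2T)$. Then $|\varepsilon_n|\le3Te^{-T/2}$ for all such $n$.

To count the deep functions, fix $i'$ and one such $n$. The quotient $a_{i,n+s}/a_{i',n}$ lies between $1/(2T)$ and $2T$, which leaves $O(L)$ possibilities for $(i,s)$. Each of them determines $h/h'$, since the logarithms of distinct fractions of height at most $T$ differ by $\gg T^{-2}$. Hence there are $O(RL)$ deep functions.

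To each deep function attach the number $\ell:=-\log\max_n|\varepsilon_n|$, possibly $+\infty$, where the maximum is over $a_{i',n}$ in $[T,2T)$. For these $n$, by \eqref{eq:affine},
\begin{equation}\label{eq:size}
\log a_{i',n}-\ell-O(L)\le\log|\Delta_n|\le\log a_{i',n}-\ell+O(L),
\end{equation}
except that the lower bound may fail for one $n$.

The numbers $\ell$ cut $[T,2T)$ into $O(RL)$ intervals. Each of these can be covered, apart from measure $O(B)$, by $O(L)$ disjoint intervals $[u,u+H)$ with $H\ge B$ whose distance from both of its endpoints is at least $10H$: let the lengths grow geometrically away from the endpoints. These intervals are the ranges. Note that $H\le T/10$.

Suppose that $|\Delta_n|\le e^H$ for two values of $n$ in a range. For those values $|\varepsilon_n|\ll e^{H-T}$, so $\varepsilon$ is deep. By construction, either $\ell\le u-10H$ or $\ell\ge u+11H$. Since $H\ge L^6$, the first alternative contradicts the lower bound in \eqref{eq:size}. In the second, the upper bound gives $|\Delta_n|\le e^{-H}$ throughout the range.
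\end{proof}

Next we show that a relation whose coefficients vary can occur only a few times in a window.

\begin{lem}\label{lem:sporadic}
Fix a window $[x,x')$, a stream $(i',h')$ with $h'\le H\le T$, a strand $i$ and a shift $s$. Let $\mathcal N$ be the set of $n$ for which $a_{i',n}$ is a control point and
\[
|h_na_{i,n+s}-h'a_{i',n}|\le e^x
\]
for some positive integer $h_n\le H$. Then $h_n$ is unique. Moreover, either it is constant on $\mathcal N$, or $\#\mathcal N\ll\log H$.
\end{lem}

\begin{proof}
A control point is at least $e^{x+B/3}$. Hence $\log h_n=\theta(n)+O(e^{-B/3})$, where
\[
\theta(n):=\log(h'a_{i',n}/a_{i,n+s})
\]
is affine. This proves uniqueness. For $n_1<n_2<n_3$ in $\mathcal N$ we obtain
\[
(n_3-n_2)\log h_{n_1}+(n_2-n_1)\log h_{n_3}-(n_3-n_1)\log h_{n_2}\ll We^{-B/3}.
\]
The left-hand side is the logarithm of a fraction of height $e^{O(WL)}$. Since $B\ge WL^2$, it must vanish.

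It follows that, for each prime $p$, the $p$-adic valuation of $h_n$ is an affine function of $n\in\mathcal N$. If $h_n$ is not constant, one of these functions is injective. Its values are integers in $[0,\log_2H]$, which bounds $\#\mathcal N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Take the ranges of Lemma \ref{lem:ranges} and fix one of them. Call two streams \emph{linked} if, for one of their two orderings and some shift $s$, we have $|\Delta_n|\le e^{-H}$ throughout the range. Go through the streams with $h_\sigma\le H$ in order of non-decreasing $h_\sigma$, and put a stream into $\cS$ unless it is linked to one already there. Then no two distinct members of $\cS$ are linked. Every stream $\sigma$ has a \emph{representative} $\sigma_0\in\cS$ which is linked to it and satisfies $h_{\sigma_0}\le h_\sigma$.

(a) A link matches points whose scales differ by at most $L+1<R/2$. Thus only $O(1)$ points in $[u,y)$ are left unmatched, and matched exponentials differ by $O(e^{-H})$. Therefore $S_\sigma=S_{\sigma_0}+O(1)$. Replacing every stream by its representative costs $O(\sum_\sigma1/h_\sigma)=O(RL)$.

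It remains to bound the resulting coefficient of $\sigma_0$. Let $a_0$ be a point of $\sigma_0$ nearest to the middle of the range. Each stream $\sigma$ represented by $\sigma_0$ has a point $a$ with $|h_\sigma a-h_{\sigma_0}a_0|\le1$. This point determines $\sigma$, and $a\le2a_0$. Summing $k$ geometric series gives
\[
|c'_{\sigma_0}|\ll\sum_{a\le2a_0}\frac{a}{h_{\sigma_0}a_0}\ll\frac1{h_{\sigma_0}}.
\]

(b) Write $\sigma'=(i',h')$, $a'=a_{i',n}$ and $a=a_{i,n+s}$. By \eqref{eq:near}, $|\log(a/a')|\le\log H+1$. By \eqref{eq:dirichlet}, for fixed $(i,s)$ this logarithm changes by only $O(1)$ across the window. So only $O(\log H)$ pairs $(i,s)$ occur.

Apply Lemma \ref{lem:sporadic} to each of them. The pairs for which $h_n$ is not constant account for $O(L^2)$ triples. For any other pair, the stream $\sigma$ is constant. It differs from $\sigma'$, since distinct points of one stream cannot satisfy \eqref{eq:near}. Thus $\sigma$ and $\sigma'$ are not linked, and Lemma \ref{lem:ranges} shows that $|\Delta_n|>e^H$ with at most one exception. Discard this exception and the one in \eqref{eq:affine}. If $n_1<n_2$ are among the remaining indices, then
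\[
\frac{|\Delta_{n_2}|}{|\Delta_{n_1}|}\gg\frac{e^{(R-1)(n_2-n_1)}}{n_2-n_1}.
\]
As $R\ge L^2$, the remaining differences satisfy \eqref{eq:run}.
\end{proof}

\section{Proof of Theorems \ref{thm:finite} and \ref{thm:countable}}\label{sec:proof}

For every sufficiently large $T=2^\nu$, take the ranges of Proposition \ref{prop:main} and partition each of them into windows. We refer to these as the ranges and windows of \emph{stage} $T$. All of them, as well as the runs, are deterministic. Put $M:=L^2$.

\subsection{A random dilation}
For large $y$, let $J(y)$ be the dyadic interval containing $\alpha$ whose length lies in $(e^{-y}/2,e^{-y}]$, and let $\cF_y$ be the $\sigma$-algebra generated by $J(y)$. We define a random $\alpha\in J_0$ by choosing its binary digits in order. They are fair and independent of the past, except in the \emph{biased zone} $[x+M,x'-M]$ of each window $[x,x')$.

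In that zone, given $J(x+M)$, we choose $J(x'-M)$ among its dyadic subintervals of the appropriate length. The probability of a subinterval is proportional to the value of $1+f$ at its centre. The \emph{bias} $f$ is a real function, determined by $\cF_{x-M}$ and specified below, which always satisfies
\begin{equation}\label{eq:small}
|f|\le L^{-2}\quad\text{on }J(x-M).
\end{equation}
This bound alone ensures cancellation along runs.

\begin{lem}\label{lem:runs}
Let $B\le H\le T$, and let $m_1,\dots,m_w$ satisfy \eqref{eq:run}. Then
\[
\frac1W\Bigl|\sum_{l\le w}e(m_l\alpha)\Bigr|\ll(\log H)^{-2}+L^{-4/3}
\]
outside an event of probability $O(\exp(-cL^{4/3}))$, where $c>0$ is a constant.
\end{lem}

\begin{proof}
Put $y_l^\pm:=\log|m_l|\pm2\log\log H$. The intervals $[y_l^-,y_l^+]$ are disjoint and lie above $H/2$. At such scales the biased zones, of whatever stage, are separated by $\gg(\log H)^2$, and their biases are $O((\log H)^{-2})$. Each of the intervals therefore meets at most one zone. Given $\cF_{y_l^-}$, the law of $J(y_l^+)$ has density $1+O((\log H)^{-2})$ with respect to the uniform law.

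Let $\alpha_l$ be the centre of $J(y_l^+)$. Then
\[
e(m_l\alpha)-e(m_l\alpha_l)\ll(\log H)^{-2},\qquad
\E\bigl[e(m_l\alpha_l)\mid\cF_{y_l^-}\bigr]\ll(\log H)^{-2},
\]
with absolute constants. Apply Azuma's inequality to the centred variables, with deviation $W^{1/2}L^{2/3}=WL^{-4/3}$.
\end{proof}

\subsection{The choice of bias}
Fix a window $[x,x')$, let $\cS$ be the set of streams of its range, and write $J=J(x-M)$. For $\sigma\in\cS$, let $X_\sigma(\alpha)$ be the \emph{sum} of $e(h_\sigma a\alpha)$ over the points of $\sigma$ in the window. Let $Y_\sigma(\alpha)$ be the \emph{mean} of $e(h_\sigma a\alpha)$ over its control points. Define the matrix
\[
G_{\sigma\sigma'}:=\av_J\bigl(X_\sigma\overline{Y_{\sigma'}}\bigr)\qquad(\sigma,\sigma'\in\cS).
\]
We write $\|\cdot\|$ for the operator norm on $\ell^1(\cS)$, that is, the largest absolute column sum.

\begin{lem}\label{lem:gram}
With probability $1-O(T^{-2})$, every window of stage $T$ satisfies
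\begin{equation}\label{eq:gram}
\|G-\mathrm{Id}\|\le\tfrac12.
\end{equation}
\end{lem}

\begin{proof}
There are $T^{O(1)}$ runs in the stage, so we may assume that the conclusion of Lemma \ref{lem:runs} holds for all of them. Fix a column $\sigma'$ and expand it into terms $\av_Je(m\,\cdot)$, where $m=h_\sigma a-h_{\sigma'}a'$. All these terms carry the same weight, which is $\asymp1/W$.

The terms with $(\sigma,a)=(\sigma',a')$ give the column of the identity matrix. Those with $|m|>e^x$ are negligible, because $|J|\asymp e^{M-x}$. The exceptional triples of Proposition \ref{prop:main}(b) contribute $O(L^2/W)$ to the column sum.

In a run, all but $O(L)$ of the differences satisfy $|m_l||J|\le1/T$. For these, $\av_Je(m_l\,\cdot)=e(m_l\alpha)+O(1/T)$. Each run contributes to a single entry of the column, so
\[
\|G-\mathrm{Id}\|\ll\frac{L^2}{W}+\log H\,\bigl((\log H)^{-2}+L^{-4/3}\bigr).
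\]
This tends to zero as $T\to\infty$, since $L^6\le H\le T$.
\end{proof}

Let $\widetilde X_\sigma$ be the value of $X_\sigma$ at the centre of $J(x'+M)$. It differs negligibly from $X_\sigma(\alpha)$. Within each range we treat the odd-numbered and the even-numbered windows as two separate \emph{chains}. Number the windows of a chain by $t=1,2,\dots$, and put
\[
U_t:=\widetilde X_1+\dots+\widetilde X_t\in\mathbb C^{\cS},\qquad U_0:=0.
\]
If $[x,x')$ is the $t$-th window, then $U_{t-1}$ is $\cF_{x-M}$-measurable, because consecutive windows of a chain are at least $B$ apart.

Put $\gamma:=B^{-5}$. When \eqref{eq:gram} holds, define
\begin{equation}\label{eq:bias}
d_\sigma:=-\frac{\gamma}{h_\sigma}U_{t-1,\sigma},\qquad
f^*:=2\operatorname{Re}\sum_{\sigma'\in\cS}(G^{-1}d)_{\sigma'}\overline{Y_{\sigma'}}.
\end{equation}
Call the window \emph{active} if \eqref{eq:gram} holds and $|f^*|\le L^{-2}$ on $J$. We take $f=f^*$ in an active window and $f=0$ otherwise. This completes the definition of $\alpha$, and \eqref{eq:small} always holds.

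The frequencies of $f$ have absolute values between $e^{x+B/3}$ and $Te^{x'-B/3}$, and the absolute values of its coefficients sum to $T^{O(1)}$. Hence $f$ has negligible mean on each possible $J(x+M)$, and negligible oscillation on each possible $J(x'-M)$. No other biased zone affects the digits between scales $x-M$ and $x'+M$. Thus, given $\cF_{x-M}$, the law of $J(x'+M)$ has density $1+f$ with respect to the uniform law, up to a negligible error.

The averages $\av_JX_\sigma$ and $\av_J(X_\sigma Y_{\sigma'})$ are negligible. In an active window we therefore have, up to negligible errors,
\begin{equation}\label{eq:drift}
\E\bigl[\widetilde X_{t,\sigma}\mid\cF_{x-M}\bigr]
=\av_J(X_\sigma f)=(GG^{-1}d)_\sigma=-\frac{\gamma}{h_\sigma}U_{t-1,\sigma}.
\end{equation}
The coefficient $\gamma/h_\sigma$ is deterministic, although $G$ depends on the earlier digits.

\subsection{Concentration}
For $z,U\in\mathbb C^{\cS}$ write
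\[
[z,U]:=\sum_{\sigma\in\cS}\frac{z_\sigma U_\sigma}{h_\sigma}.
\]
Along a chain, let $\xi_t:=\widetilde X_t-\E[\widetilde X_t\mid\cF_{x-M}]$, where $[x,x')$ is the $t$-th window. These are martingale differences, whether or not the windows are active. Define
\[
V_{t,\sigma}:=\sum_{s\le t}\Bigl(1-\frac{\gamma}{h_\sigma}\Bigr)^{t-s}\xi_{s,\sigma},
\qquad\Lambda:=B^4L^2.
\]
By \eqref{eq:drift}, the vector $U_t-V_t$ is negligible whenever the first $t$ windows of the chain are active.

\begin{lem}\label{lem:conc}
For each $t$ and each fixed $z$ with $\|z\|_\infty\le1$,
\[
\mathbb P\bigl(|[z,V_t]|>\Lambda\bigr)\le4\exp(-cBL^3),
\]
where $c>0$ is a constant.
\end{lem}

\begin{proof}
We use Freedman's inequality \cite{Fr}. If real martingale differences are bounded by $b$, and their conditional variances sum to at most $v$, then their sum exceeds $\Lambda$ in absolute value with probability at most $2\exp(-\Lambda^2/(2v+2b\Lambda))$.

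The $s$-th increment of $[z,V_t]$ is obtained by centring a sum of $O(B)$ terms, one for each point $a$ of the $s$-th window. Each term has the form
\[
\sum_{h\le H}v_h\,e(ha\alpha),\qquad |v_h|\le\frac1h\Bigl(1-\frac\gamma h\Bigr)^{t-s},
\]
with $\alpha$ rounded to the centre of $J(x'+M)$. Hence the increments are $O(BL)$.

The interval $J$ contains many periods of such a term, and the conditional density is at most $2$. By Parseval's identity, the conditional second moment of the term is $O(\sum_h|v_h|^2)$, up to a negligible error. By the Cauchy--Schwarz inequality, the conditional variances therefore sum to
\[
\ll1+B^2\sum_{h\le H}\frac1{h^2}\sum_{r\ge0}\Bigl(1-\frac\gamma h\Bigr)^{2r}
\ll\frac{B^2L}{\gamma}=B^7L.
\]
Apply Freedman's inequality to the real and imaginary parts.
\end{proof}

\begin{lem}\label{lem:active}
With probability $1-O(T^{-2})$, every window of stage $T$ is active.
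\end{lem}

\begin{proof}
Suppose that \eqref{eq:gram} holds in the $t$-th window of a chain, so that $\|G^{-1}\|\le2$. For $\vartheta\in J$, formula \eqref{eq:bias} reads
\begin{equation}\label{eq:fz}
f^*(\vartheta)=-4\gamma\operatorname{Re}[z,U_{t-1}],\qquad
z_\sigma:=\frac12\sum_{\sigma'}(G^{-1})_{\sigma'\sigma}\overline{Y_{\sigma'}(\vartheta)},
\end{equation}
and $\|z\|_\infty\le1$.

The vector $z$ is random, but it has few degrees of freedom. Let $\vartheta_0$ be the centre of $J$. Then $G$ is a function of the numbers $a\vartheta_0\bmod1$, and $Y(\vartheta)$ is a function of the numbers $a\vartheta\bmod1$, where $a$ runs over the $O(B)$ points of the window. Both functions have Lipschitz constant $T^{O(1)}$. Also, inversion is Lipschitz on the matrices satisfying \eqref{eq:gram}. So the set of all possible vectors $z$ has a deterministic $T^{-3}$-net, in the supremum norm, with $\exp(O(BL))$ elements.

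By Lemmas \ref{lem:gram} and \ref{lem:conc}, with probability $1-O(T^{-2})$ every window of the stage satisfies \eqref{eq:gram} and has $|[z,V_{t-1}]|\le\Lambda$ for all $z$ in its net. On this event we argue by induction along each chain.

If the first $t-1$ windows are active, then $U_{t-1}-V_{t-1}$ is negligible. Trivially $\sum_\sigma|U_{t-1,\sigma}|/h_\sigma\ll TL$. Hence $|[z,U_{t-1}]|\le\Lambda+1$ for every possible $z$, and \eqref{eq:fz} gives
\[
\sup_J|f^*|\le4\gamma(\Lambda+1)\ll L^2/B\le L^{-4}.
\]
So the $t$-th window is active too.
\end{proof}

\subsection{The almost sure bound}
For $T\le y\le2T$, let $\mathcal E_j(T,y)$ be the unnormalized discrepancy of the numbers $\alpha a$, where $a$ runs over the points of the $j$-th progression in $[T,y)$. In other words, it is the supremum over $I$ of $\bigl|\sum_a(\mathbf 1_I(\{\alpha a\})-|I|)\bigr|$.

\begin{prop}\label{prop:stage}
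With probability $1-O(T^{-2})$, we have $\mathcal E_j(T,y)\ll L^{20k+30}$ for all $j\le k$ and $T\le y\le2T$.
\end{prop}

\begin{proof}
Fix a range $[u,u+H)$. It contains $O(H)$ points. At a cost of $O(1)$ we may therefore restrict to the $O(T^2)$ intervals $I$ with endpoints in $T^{-1}\mathbb Z$.

The indicator of $I$ has a majorant and a minorant which are trigonometric polynomials of degree at most $H$, with constant term $|I|+O(1/H)$ and $h$-th coefficient $O(1/|h|)$; see \cite[Chapter 1]{Mo}. Sum these polynomials over the points of the $j$-th progression in $[u,y)$, and apply Proposition \ref{prop:main}(a). The unnormalized discrepancy of these points is then
\[
\ll RL+\max_{z\in\mathcal Z}\bigl|[z,S(y,\alpha)]\bigr|,
\]
where $\mathcal Z$ is a deterministic set of $O(T^2)$ vectors with $\|z\|_\infty\le1$.

At a further cost of $O(B)$ we may assume that $y$ is an endpoint of a window. Then $S(y,\alpha)$ is, up to a negligible error, the sum of two vectors $U_t$, one from each chain. By Lemmas \ref{lem:conc} and \ref{lem:active}, with probability $1-O(T^{-2})$ every initial segment of every range contributes $O(\Lambda)$.

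There are $O(RL^2)$ ranges, and $O(RLB)$ points of the stage lie in none of them. By \eqref{eq:dirichlet},
\[
\mathcal E_j(T,y)\ll RL^2\Lambda+RLB\ll R^5L^{20}\ll L^{20k+30}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By the Borel--Cantelli lemma, almost surely the bound of Proposition \ref{prop:stage} holds at all but finitely many stages. The first $N$ terms of each progression have scale $O(N)$, so they meet $O(\log N)$ stages. Hence, almost surely,
\[
ND_N(\alpha\lambda_j\beta_j^n)\ll(\log N)^{20k+31}\qquad(1\le j\le k).
\]

Let $\mu$ be the law of $\alpha$. Only $o(y)$ biased zones begin below scale $y$, and by \eqref{eq:small} each of them multiplies the probability of a dyadic interval by at most $2$. Thus $\mu(J)\ll_\delta|J|^{1-\delta}$ for every interval $J$ and every $\delta>0$. By the mass distribution principle, every set of full $\mu$-measure has Hausdorff dimension one. Since $J_0$ was an arbitrary dyadic interval, the theorem follows.
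\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:countable}]
Use the same construction, but at stage $T$ include only the first $k(T)$ progressions, where $k(T)$ is non-decreasing and tends to infinity.

Earlier stages enter the analysis of stage $T$ only through Lemma \ref{lem:runs}. That lemma uses only \eqref{eq:small} and the separation of the biased zones, neither of which depends on the progressions used earlier. So if $k(T)$ grows slowly enough, Proposition \ref{prop:stage} gives
\[
\mathcal E_j(T,y)\le L^{20k(T)+31}\qquad(j\le k(T),\ T\le y\le2T)
\]
with probability at least $1-1/T$. We may also require that $40k(N^2)+64\le\omega(N)$ for large $N$.

Fix $j$. For large $N$, the first $N$ terms of the $j$-th progression have scale below $N^2$, and this progression is included at all but finitely many stages. Summing over the stages, we find that almost surely
\[
ND_N(\alpha\lambda_j\beta_j^n)\ll_j(2\log N)^{20k(N^2)+32}\le(\log N)^{\omega(N)}
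\]
for all large $N$. The dimension statement follows as before.
\end{proof}

\end{document}
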